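\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Mtheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eu}{\mathbf e}
\newcommand{\sT}{\mathsf T}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Td}{\mathrm{Td}}
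\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}
\title[Birational models of complete intersections]{On the birational models of complete intersections and cyclic covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complete intersection of odd dimension $n\ge3$ and multidegree $(d_1,\dots,d_c)$. We prove that on every smooth projective variety birational to $X$, the Gromov--Witten counts of minimal rational curves through a point, with divisor conditions, are divisible by $\prod(d_i-1)!$. There is no restriction on the Fano index, and a similar statement holds for cyclic covers. The proof uses localization in Morava $E$-theory of large height.

As an application, we determine all odd dimensions and multidegrees for which some smooth complete intersection is birational to a conic bundle. In particular, no smooth intersection of a quadric and a cubic in $\PP^5$ is birational to a conic bundle, and neither is any smooth quartic or quartic double space of odd dimension at least three. We also obtain sharp restrictions on fibrations in rational surfaces and in hypersurfaces.
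\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hodge atoms \cite{KKPY} have made Gromov--Witten theory a tool for rationality problems. With their help, Brockhof--Galindo--Katzarkov--Martins \cite{BGKM} prove that every smooth member of three families is nonrational: the intersections of a quadric and a cubic in $\PP^5$, the quartic double fivefolds, and the quartic fivefolds. We study a finer question, in all dimensions: which fibrations can such a variety acquire after a birational modification? The closest earlier results are the following.

\begin{itemize}
\item[1)] Atoms and the quantum connection also give the nonrationality of every smooth $(2,3)$ fivefold \cite{CKK} and of every smooth member of eighteen families of weighted fourfolds \cite{CHL}. In \cite{CCKKM} it is asked whether nonrationality holds whenever the index is smaller than the largest degree. Conic bundle structures on threefolds, including quartic double solids, are studied with atoms in \cite{CKPZ}.

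\item[2)] Birational rigidity excludes conic bundle structures on smooth hypersurfaces of index one \cites{IM,dF} and on a general $(2,3)$ threefold \cite{IP}. General hypersurfaces of index two and large dimension are treated in \cite{Puk}.

\item[3)] By reduction modulo $p$, Koll\'ar \cite{Kol} shows that a very general $n$-dimensional hypersurface of degree $d\ge3\lceil(n+3)/4\rceil$ is not birational to a conic bundle. See \cites{CCJS,Fia} for related work.

\item[4)] Very general hypersurfaces of degree at least five are not stably rational \cite{Hot}; see \cite{BBPZ} for quartics. On the other hand, there are stably rational smooth cubics in every dimension at least three \cite{TZ}.
\end{itemize}

We work over $\C$ and consider smooth varieties $X$ of dimension $n\ge3$ of two kinds.
\begin{itemize}
\item[(A)] Complete intersections in $\PP^{n+c}$ of multidegree $(d_1,\dots,d_c)$, with all $d_i\ge2$.
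\item[(B)] Cyclic covers $\pi\colon X=\{\sigma^r=f\}\to V$ of degree $r\ge2$. Here $V$ is any smooth projective variety, $L$ is very ample on $V$, $\sigma$ is the fiber coordinate of $L^e$, and $f\in H^0(V,L^d)$ with $d=re>0$.
\end{itemize}
A \emph{conic bundle} is a morphism with general fiber $\PP^1$. Rational varieties are ruled, and ruled varieties are birational to conic bundles.

\begin{Mtheorem}[= Theorem~\ref{thm:conic}]\label{M1}
Let $n\ge3$ be odd.
\begin{itemize}
\item[(a)] Some smooth $n$-dimensional complete intersection of multidegree $(d_1,\dots,d_c)$ is birational to a conic bundle if and only if the multidegree is $(2,\dots,2)$ and $n\ge2c-3$, or it is $(2,\dots,2,3)$ and $n\ge2c+1$.
\item[(b)] No $n$-dimensional cyclic cover as in \textup{(B)} with $d\ge4$ is birational to a conic bundle.
\end{itemize}
\end{Mtheorem}

Thus each of the three main theorems of \cite{BGKM} holds with ``not birational to a conic bundle'' in place of ``nonrational'', and the two results on fivefolds hold in every odd dimension $n\geq3$.

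Theorem~\ref{M1} comes from a congruence. In case (B), let $\delta(X)$ be the product of the primes $p\le d$ that do not divide $r$. In case (A), set
\[
\delta(X)=\begin{cases}
2^{\,c-\lceil n/2\rceil}&\text{for multidegree $(2,\dots,2)$ and $n\le2c-2$,}\\
4&\text{for multidegree $(2,\dots,2,3)$ and $n\le 2c$,}\\
\prod_i(d_i-1)!&\text{otherwise.}
\end{cases}
\]
To include even dimensions, we use the following condition, which is empty when $n$ is odd:
\begin{equation}\tag{$*$}\label{star}
\text{every algebraic class in $H^n(X,\Q)$ is pulled back from $\PP^{n+c}$, respectively from $V$.}
\end{equation}
Call a nonzero numerical curve class $\beta$ on a variety $Y$ \emph{simple} if the one-pointed genus-zero stable maps of class $\beta$ through a general point have no automorphisms. The class of a rational curve of least degree through a very general point is an example.

\begin{Mtheorem}[= Theorem~\ref{thm:div}]\label{M2}
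Let $X$ be as in \textup{(A)} or \textup{(B)} and satisfy \eqref{star}. Let $Y$ be a smooth projective variety birational to $X$, let $\beta$ be a simple class on $Y$, and let $\gamma_1,\dots,\gamma_m$, $m\ge1$, be nonempty products of divisor classes. Then
\[
\langle\pt,\gamma_1,\dots,\gamma_m\rangle^Y_{0,\beta}\equiv0\pmod{\delta(X)}.
\]
\end{Mtheorem}

The same congruence restricts fibrations with larger fibers.

\begin{Mtheorem}[= Theorem~\ref{thm:fib}]\label{M3}
Let $X$ be as in Theorem~\ref{M2}, and let $Y\to B$ be a fibration with $Y$ birational to $X$.
\begin{itemize}
\item[(a)] If the general fiber is a rational surface, then $8\nmid\delta(X)$.
\item[(b)] If the generic fiber is a smooth complete intersection in $\PP^N_{\C(B)}$ of multidegree $(d_i')$ with $\sum d_i'<N$, then $\delta(X)$ divides $\prod d_i'!$.
\item[(c)] If the general fiber is uniruled of dimension $m$, then $\delta(X)$ is bounded in terms of $m$ alone.
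\end{itemize}
\end{Mtheorem}

For a hypersurface of degree $d$, part (a) gives $d\le4$, and part (b) gives $d'\ge d-1$ when the fibers are hypersurfaces of degree $d'$. Both bounds are attained.

The method has limits. Condition \eqref{star} cannot be dropped from Theorem~\ref{M2}, since there are rational cubics of every even dimension, and we prove nothing when it fails. We make no claim about stable rationality. Finally, one may expect the bound $d\le m+2$ in (c) for hypersurfaces; we obtain it only for $m\le2$.

\medskip

The reason for the congruence is that the coefficients $(dk)!/k!^{\,n+2}$ of the mirror formula have in the numerator a higher power of $p$, as one of the factors, than any factor of the denominator, for each prime $p\le d$. In Morava $E$-theory of large height this one factor cancels all the poles modulo the maximal ideal, and integrals over orbifolds have no denominators. Gromov--Witten invariants in such theories were introduced by Abouzaid--McLean--Smith \cite{AMS}, and equivariant localization for them is studied by Yan \cite{Yan}. Our computation adapts ideas of Givental \cite{Giv}, Gathmann \cite{Gat} and Ciocan-Fontanine--Kim \cite{CK}. The passage to birational models is an analog, modulo $p$, of the theorem of Hu--Li--Ruan \cite{HLR} on symplectic uniruledness.

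\subsection*{Organization}
Section~\ref{sec:E} collects the background on $E$-theory. Section~\ref{sec:GW} proves a vanishing theorem for twisted invariants through a point. Section~\ref{sec:obs} carries such vanishing to birational models, and Section~\ref{sec:ex} treats the varieties (A) and (B). Appendix~\ref{app} proves a boundary formula used in Section~\ref{sec:GW}.

\section{Morava $E$-theory of orbifolds}\label{sec:E}

Apart from the elementary Lemma~\ref{lem:height}, this section recalls known material in the form we need. Fix a prime $p$ and an integer $v\ge1$.

\subsection{Cobordism and power operations}
The cohomology of a quotient stack is that of its Borel construction. We write $\MU(Z)$ for the degree-zero part of $p$-local periodic complex cobordism, taken as an inverse limit over finite subcomplexes. Euler classes are denoted by $\eu$, the formal group law by $+_F$, and its $i$-series by $[i](u)$. We put
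\[
[k]!=[1](u)\,[2](u)\cdots[k](u).
\]
The power operations $P_m\colon\MU(Z)\to\MU([Z^m/\Sigma_m])$ of \cite{tD} are multiplicative. They are compatible with pullbacks, Thom classes and iteration, hence also with Euler classes and Gysin maps. They satisfy
\begin{equation}\label{eq:sum}
P_m(\alpha+\alpha')=\sum_{i+j=m}\operatorname{tr}_{\Sigma_i\times\Sigma_j}^{\Sigma_m}\bigl(P_i(\alpha)\times P_j(\alpha')\bigr).
\end{equation}
All power operations below are taken in $\MU$.

\subsection{Large height}
Let $E$ be Morava $E$-theory of height $h$ at $p$, with a complex orientation. Its coefficient ring $E^0$ is a complete regular local ring with maximal ideal $\fm$, and $\fm^v\cap\Z=p^v\Z$. Put $\Phi_1=u$, and $\Phi_q=[q](u)/[q/p](u)$ for a power $q>1$ of $p$. Up to units of $E^0[[u]]$,
\[
[k]!=\prod_q\Phi_q^{\fl{k/q}},\qquad \Phi_q\equiv u^{q^h-(q/p)^h}\pmod\fm\quad(q>1).
\]

\begin{lemma}\label{lem:height}
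Suppose that $p^{h-1}\ge4M$. Then a product of $v$ factors $\Phi_q$, each with $q>k\ge1$, lies in the ideal $\fm^v+([k]!^M)$.
\end{lemma}

\begin{proof}
Let $q>k$. Modulo $\fm$, the order of $[k]!$ in $u$ is at most $\sum_{q'\le q/p}(q/q')\,q'^{\,h}\le2q^h/p^{h-1}$, where $q'$ runs over powers of $p$. The order of $\Phi_q$ is at least $q^h/2$. Hence $\Phi_q\in\fm+([k]!^M)$, and we multiply $v$ such relations.
\end{proof}

\subsection{Integration}
A \emph{virtual orbifold} is a quasi-smooth derived Deligne--Mumford stack that embeds as a closed substack of a smooth proper Deligne--Mumford quotient stack. Stacks of genus-zero stable maps to smooth projective varieties are examples. So are their fixed loci, their finite quotients, and their fiber products over smooth varieties, which are always taken in the derived sense.

Let $IZ$ be the stack of points of $Z$ equipped with a continuous homomorphism from $\Z_p^h$ to the automorphism group. Its tangent complex is the fixed part of that of $Z$. The character theory of \cite{HKR} (see also \cite{LPS}) gives a $\Q$-algebra $C_0\supset E^0$ and a natural ring map
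\[
\chi\colon E^*(Z)\longrightarrow H^*(IZ;C_0),
\]
which becomes an isomorphism of $\Z/2$-graded rings after tensoring with $C_0$. On a component of $IZ$, a line bundle has a Chern class $x$ and an isotropy character, which corresponds to a torsion point $\zeta$ of the formal group. Its Euler class has character $\zeta+_F\exp_F(x)$. Let $\Td$ be the multiplicative class equal to $x/\exp_F(x)$ if $\zeta=0$ and to $(\zeta+_F\exp_F(x))^{-1}$ otherwise. Using the ordinary rational virtual class, define
\begin{equation}\label{eq:char}
\int_Z c=\int_{[IZ]^{\vir}}\chi(c)\,\Td(T_Z),\qquad c\in E^0(Z).
\end{equation}

\begin{proposition}[cf.\ \cites{AMS,Che,Gan}]\label{prop:int}
The integral \eqref{eq:char} lies in $E^0$.
\end{proposition}

\begin{proof}
First let $Z=M$ be smooth. Slant product with the class of the diagonal identifies the $K(h)$-local $E$-homology of $M$ with its $E$-cohomology. This is the duality of \cite{Che}: on an orbifold chart it is the self-duality of classifying spaces of finite groups \cites{GS,Str}, and it globalizes by Mayer--Vietoris. The preimage of $1$ is a functional $E^0(M)\to E^0$ which, applied to one factor of the diagonal class, gives $1$. The character of the diagonal class is $[\Delta_{IM}]/\Td(T_M)$. By rational Poincar\'e duality on $IM$, the functional is therefore \eqref{eq:char}.

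In general, embed $Z$ in a smooth $M$, with virtual normal bundle $\Ob$. Patching local equations with a partition of unity gives a smooth section, with zero set $Z$, of an extension of $\Ob$ to a neighborhood. Let $[Z]$ be the pullback of the Thom class by this section. Its character is $[IZ]^{\vir}/\Td(\Ob)$, so $\int_Zc=\int_Mc\,[Z]$.
\end{proof}

We integrate classes in $\MU(Z)$ through the orientation. The description by Thom classes shows that the integral is multiplicative for products, invariant under deformations, and compatible with Gysin maps of immersions, finite coverings and zero loci of sections. If $Z$ has trivial automorphism groups and $c$ is a product of $\operatorname{vdim}Z$ Euler classes of line bundles, then \eqref{eq:char} is the usual intersection number.

\subsection{Localization}
Let a torus $T$ act trivially on $Z$. An equivariant bundle is \emph{moving} if the trivial character does not occur in it. A \emph{fraction} is an expression $\alpha/\eu(G)$ with $\alpha\in\MU(Z\times BT)$ and $G$ moving. Power operations act on numerator and denominator.

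Some power of any line bundle on $Z$ descends to the coarse space, where Euler classes are nilpotent. It follows that Euler classes of line bundles on $Z$ are nilpotent modulo $\fm^v$. It also follows, by the splitting principle, that $\eu(G)$ becomes invertible once the Euler classes of the nontrivial characters of $T$ are inverted. So fractions can be integrated. From now on we take the values in
\[
\Lambda=\Lambda_T=\bigl(E^0(BT)/\fm^v\bigr)\bigl[\eu(\lambda)^{-1}:\lambda\text{ a nontrivial character of }T\bigr].
\]
Each $[i](u)$ with $i\ne0$ is invertible in $\Lambda((u))$. A series is \emph{regular} if its coefficients lie in $\Lambda[[u]]$.

\begin{lemma}[cf.\ \cites{GP,Yan}]\label{lem:loc}
Let $S=\C^\times$, with equivariant parameter $u$, act on $Z$ and on an ambient smooth stack $M$. Replace $S$ by a finite cover acting trivially on the fixed components $Z_i$. For every $S$-equivariant fraction $c$, the sum $\sum_i\int_{Z_i}c/\eu(N^{\vir}_{Z_i})$ is regular.
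\end{lemma}

\begin{proof}
The finite approximations of the Borel construction for $S$ are virtual orbifolds, so $c$ has an equivariant integral in $\Lambda[[u]]$. Away from the fixed locus of $M$ the stabilizers in $S$ have bounded order, so a power of some $[i](u)$ kills the equivariant cohomology there. The Atiyah--Bott argument thus applies to $M$. Apply it to $c\,[Z]$. On the fixed locus, $[Z]$ restricts to the class of the $Z_i$ times the Euler class of the moving part of $\Ob$. The equivariant integral is therefore the stated sum.
\end{proof}

\section{Gromov--Witten invariants through a point}\label{sec:GW}

All stable maps have genus zero and a distinguished marking $x_0$, the \emph{root}. Its cotangent line is $\Psi$, and $\psi=\eu(\Psi)$. Curve classes are numerical classes.

\subsection{Correlators}
Let $Y$ be smooth and projective. Write $\sT$ for the universal line bundle on $B\C^\times$, and $\tau=\eu(\sT)$.

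\begin{definition}
An \emph{insertion} on $Y$ is a triple $(Z,f,\alpha)$ consisting of a virtual orbifold, a morphism $f\colon Z\to Y$, and a fraction $\alpha$ on $Z\times B\C^\times$. To \emph{place} it at a marking is to take the fiber product with $Z$ over the evaluation map and to multiply the integrand by $\alpha$, with $\sT$ the tangent line at the marking. To place it $m$ times is to use $m$ markings, divide by $\Sigma_m$, and multiply by $P_m(\alpha)$. It \emph{vanishes at} $x$ if $\alpha$ restricts to zero on $f^{-1}(x)$.

An \emph{input} is a sum of insertions whose coefficients are monomials in formal variables, with finitely many terms for each monomial. We treat it as one insertion on the disjoint union.
\end{definition}

Fix $x\in Y$ and a \emph{twist} $\cN$, that is, a direct sum of line bundles on $Y$ with nontrivial $T$-weights. Put $\Theta=\eu(R\Gamma(C,\cN(-x_0)))^{-1}$. Let $a$ and $t$ be inputs, where $t$ has no constant term. For a power series $g$, define the \emph{correlator}
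\[
\langle g;a;t\rangle_\beta=\sum_{m\ge0}\int g(\psi)\,\Theta\,\alpha_a\,P_m(\alpha_t).
\]
The integral is over stable maps of class $\beta$ that send the root to $x$, with $a$ placed once and $t$ placed $m$ times. It does not depend on $x$. Set
\[
\cS(a;t)=\sum_\beta Q^\beta\cS_\beta(a;t)=\int_{f_a^{-1}(x)}\alpha_a\big|_{\tau=u}+\sum_\beta Q^\beta\Bigl\langle\frac1{u-_F\psi};a;t\Bigr\rangle_\beta,
\]
where the first term, the \emph{unstable term}, is counted in $\cS_0$. The coefficients lie in $\Lambda((u))$.

Two moves on inputs leave all these quantities unchanged. By \eqref{eq:sum}, one may replace $(Z,f,\alpha)+(Z,f,\alpha')$ by $(Z,f,\alpha+\alpha')$. For a quasi-smooth closed immersion $i\colon Z'\to Z$, one may replace $(Z',fi,\alpha)$ by $(Z,f,i_*\alpha)$. Inputs related by these moves are called \emph{equivalent}.

\begin{lemma}\label{lem:cyclic}
Suppose that $a$ vanishes at $x$ and that $U\cdot\cS(a;t)$ is regular for some series $U$ with constant term $1$. Then $\langle g;a;t\rangle_\beta=0$ for all $g$ and $\beta$.
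\end{lemma}

\begin{proof}
We take the variables $Q$ independent of those in $a$ and $t$. Each monomial defines a functional $\ell$, sending $g$ to its coefficient in $\sum Q^\beta\langle g;a;t\rangle_\beta$. Suppose that some $\ell$ is nonzero, and take a minimal such monomial. The unstable term is zero, so the coefficient of this monomial in $U\cdot\cS$ is $\ell(1/(u-_F\psi))$. As $\psi$ is nilpotent modulo $\fm^v$, there is a largest $i$ with $\ell(\psi^i)\ne0$. Since $u-_F\psi$ is $u-\psi$ times a unit, the coefficient has a pole of order $i+1$, a contradiction.
\end{proof}

\subsection{A bound for the poles}
Let $V$ be a smooth subvariety of $\bP=\prod_i\PP^{M_i}$. For a class $\beta$ of multidegree $(k_i)$, put $D_\beta=\prod_i[k_i]!^{M_i+1}$.

\begin{lemma}\label{lem:poles}
For every input $t$ on $V$ there is a series $U$ with constant term $1$ such that $U\cdot D_\beta\cdot\cS_\beta(a;t)$ is regular for all $a$ and $\beta$.
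\end{lemma}

\begin{proof}
Consider stable maps to $V\times\PP^1$ of class $(\beta,1)$ that send the root to $(x,\infty)$. Place $a$ at a marking required to lie over $0$, and place $t$ any number of times. Let $S$ rotate $\PP^1$, with tangent weight $u$ at $0$.

For each factor of $\bP$, there is an equivariant morphism from this stack to the projective space of $(M_i+1)$-tuples of binary forms of degree $k_i$. It replaces the trees attached to the parametrized component by base points \cite{Giv}. Pull back the class of the linear subspace of tuples vanishing to order $k_i$ at $0$, and let $\eta$ be the product of these classes over $i$. On a fixed locus, $\eta$ restricts to $D_\beta$ if the whole class $\beta$ lies over $0$, and to zero otherwise.

In the first case, the parametrized component maps to $x$ in $V$. The part of the curve over $0$ contributes $\cS_\beta(a;t)$, the factor $u-_F\psi$ coming from the smoothing of the node. The part over $\infty$ has degree zero and contributes a series $U$ with constant term $1$, independent of $a$ and $\beta$. The weights for moving the two points of attachment cancel against the two conditions on the markings. Now apply Lemma~\ref{lem:loc} to $\eta\,\Theta\,\alpha_aP_m(\alpha_t)$.
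\end{proof}

\subsection{Twisted invariants}
Let $\cV$ be an integral combination of line bundles on $\bP$, on each of which an auxiliary $\C^\times$, with parameter $\kappa$, acts by a weight prime to $p$. For a line bundle $\cG$ of degree $k$ on $\beta$, put
\[
J_\beta(\cG;\sT)=\cG\otimes\sT\,\frac{\sT^k-1}{\sT-1}.
\]
For $k\ge0$ this is $\cG\otimes(\sT+\dots+\sT^k)$. Extend $J_\beta$ additively, and define
\[
R_\beta(\tau)=\eu(J_\beta(\cV;\sT))\ \text{ on }\bP\times B\C^\times,\qquad
\Omega=\eu\bigl(R\Gamma(C,\cV(-x_0))\bigr)\ \text{ on }\overline{\mathcal M}_{0,1+m}(\bP,\beta).
\]
On finite subcomplexes these are Laurent series in $\kappa$. We call $\cV$ \emph{admissible} if none of them involves negative powers of $\kappa$, and we then set $\kappa=0$. A superscript $\Omega$ on a correlator, or on $\cS$, means that $\Omega$ is added to the integrand. Lemma~\ref{lem:cyclic} holds for $\cS^\Omega$ with the same proof.

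A \emph{tail} is the part of a curve that a node separates from the root. It is a stable map rooted at that node. Removing some disjoint tails, and marking their nodes, leaves a stable map called the \emph{core}. To a tail of class $\beta$ we attach the class
\[
\mu_\beta(\tau,\psi)=\frac{R_\beta(\tau)-R_\beta(\psi)}{\tau-_F\psi}\in\MU(\bP)[[\tau,\psi]].
\]
It is evaluated at the image of the node, with $\Psi$ the cotangent line of the tail and $\sT$ the tangent line of the other branch.

\begin{proposition}\label{prop:tails}
Let $\iota_s$ be the map to $\overline{\mathcal M}_{0,1+m}(\bP,\beta)$ from the stack of stable maps with an unordered set of $s$ disjoint tails. If $\cV$ is admissible, then
\[
R_\beta(\psi)=\sum_{s\ge0}\iota_{s*}\bigl(\Omega_{\mathrm{core}}\,P_s(\mu)\bigr),
\]
equivariantly for the permutations of the markings other than the root.
\end{proposition}

The proof is in Appendix~\ref{app}. We can now prove the vanishing theorem.

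\begin{theorem}\label{thm:van}
Let $\cV$ be admissible, and suppose that $R_\beta(u)|_x\in\fm^v+(D_\beta)$ for all $\beta$. Then $\langle g;a;t\rangle^\Omega_\beta=0$ for all twists and all inputs on $V$ such that $a$ vanishes at $x$.
\end{theorem}

\begin{proof}
For inputs $a',t'$, define two new inputs. The input $\mu(t')$ consists of the stacks of stable maps to $V$ of class $\beta\ne0$ with $t'$ placed $m$ times, for all $\beta$ and $m$. They map to $V$ by evaluation at the root, carry the class $\mu_\beta\Theta P_m(\alpha_{t'})$, and have coefficient $Q^\beta$. The input $\mu(a';t')$ is defined in the same way, with $a'$ placed once in addition. We claim that
\begin{equation}\label{eq:mirror}
\sum_\beta Q^\beta R_\beta(u)|_x\,\cS_\beta(a';t')=\cS^\Omega\bigl(a'+\mu(a';t');\,t'+\mu(t')\bigr).
\end{equation}
Indeed,
\[
\frac{R_\beta(u)}{u-_F\psi}=\mu_\beta(u,\psi)+\frac{R_\beta(\psi)}{u-_F\psi}.
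\]
The first summand gives the unstable term of $\mu(a';t')$. To the second we apply Proposition~\ref{prop:tails}, pulled back to the stack of maps to $V$. By the splitting property of the virtual class, a stratum is the fiber product over $V$ of the stacks of cores and of tails, and $\Theta$ factors accordingly. A tail containing the marking of $a'$ is thus a placement of $\mu(a';t')$ on the core, and the other tails are placements of $\mu(t')$. This proves \eqref{eq:mirror}.

Given $a$ and $t$, solve $t'=t-\mu(t')$ and $a'=a-\mu(a';t')$, where the signs are put on the classes. This can be done recursively, since $\mu$ raises the degree in $Q$. By equivalence of inputs, the right side of \eqref{eq:mirror} becomes $\cS^\Omega(a;t)$. By hypothesis, $R_\beta(u)|_x$ is a multiple of $D_\beta$ in $\Lambda[[u]]$. So Lemma~\ref{lem:poles}, applied to $t'$, shows that $U\cdot\cS^\Omega(a;t)$ is regular. Lemma~\ref{lem:cyclic} finishes the proof.
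\end{proof}

\section{Obstructions on birational models}\label{sec:obs}

\subsection{Degenerations}
Let $X$ and $Y$ be smooth and projective.

\begin{definition}
A \emph{degeneration of $Y$ to $X$} is a smooth projective variety $W$ with an action of $S=\C^\times$ and an equivariant morphism $W\to\PP^1$, such that:
\begin{itemize}
\item[(a)] over $\PP^1\setminus0$ it is $Y\times(\PP^1\setminus0)$, with trivial action on $Y$;
\item[(b)] $X$ is a pointwise fixed component of the fiber over $0$, and the orbit issuing from a general point $x\in X$ closes up to a section $O$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:W}
Let $X$ and $Y$ be birational, and let $L$ be ample on $X$. Then there is a degeneration of $Y$ to $X$ with $N_{X/W}=L^{-b}$ for some $b>0$.
\end{lemma}

\begin{proof}
Choose a very ample $B\in|L^b|$ such that $X^\circ=X\setminus B$ is identified with an open subset of $Y$ whose complement contains an ample divisor. Let $\varphi_i\in\cO(X^\circ)$ be a basis of $H^0(X,\cO(B))$ containing $1$. There is a very ample divisor $A$ on $Y$, supported in $Y\setminus X^\circ$, with all $\varphi_i\varphi_j\in H^0(Y,\cO(A))$. Let $\eta_l$ be a basis of this space, and choose $m\ge2$ with all $\eta_l\in H^0(X,\cO(mB))$. Let $W_0$ be the closure of the image of $X^\circ\times\C^\times$ under
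\[
(x,s)\longmapsto\bigl([\varphi_i:\varphi_i\varphi_js:\eta_ls^m],\,s\bigr)\in\PP^N\times\PP^1.
\]
Let $X_i\subset X$ and $Y_l\subset Y$ be the affine open sets where the sections $\varphi_i$ and $\eta_l$ do not vanish. The chart $\{\varphi_i\ne0,\,s\ne\infty\}$ of $W_0$ has coordinate ring $\cO(X_i)[\varphi_is]$. These charts glue to the total space of $\cO(-B)$. The chart $\{\eta_ls^m\ne0,\,s\ne0\}$ has coordinate ring $\cO(Y_l)[s^{-1}]$. These charts glue to $Y\times(\PP^1\setminus0)$, which by properness is all of $\{s\ne0\}$. Take for $W$ an equivariant projective resolution of $W_0$ that is an isomorphism over the smooth locus.
\end{proof}

Fix a degeneration $W$ and an $S$-equivariant twist $\cN$ on it. Fix also $S$-equivariant insertions $a,t_1,\dots,t_l$ on $W$, each of the form $(Z\times W,\pr_2,\alpha)$. A \emph{leg} is an $S$-fixed stable map to the fiber over $0$ whose root maps to $X$ and lies on a component not mapping into $X$. It may carry some of the given insertions. Legs form a union of components $\mathcal Z$ of the fixed loci. Each component gives an insertion on $X$ for the torus $T\times S$, with $f$ the evaluation at the root and
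\begin{equation}\label{eq:leg}
\alpha=\frac{\eu(f^*N_{X/W})\cdot\Theta\cdot(\text{classes of the insertions on the leg})}{\eu(N^{\vir}_{\mathcal Z})\cdot\eu(\sT\otimes\Psi^{-1})}.
\end{equation}
The image of $f$ lies where $X$ meets the other components of the fiber. So this insertion vanishes at a general point.

\begin{proposition}\label{prop:spec}
Consider the correlators $\langle1;a';t'\rangle$ on $X$, with twist $\cN|_X\oplus N_{X/W}$, in which $a'$ is $a|_X$ or a leg, and $t'$ is a sum of the $t_i|_X$ and of legs with independent variables. If they all vanish, then $\langle1;a|_Y;\sum\varepsilon_it_i|_Y\rangle_\beta=0$ on $Y$ for all $\beta\ne0$.
\end{proposition}

\begin{proof}
Identify $Y$ with the fiber over $\infty$. Line bundles on $Y$ extend to $W$, so $\beta$ is determined by its image in $W$. Consider stable maps to $W$ of this class with root on $O$. Place $a$ once and each $t_i$ a prescribed number of times, and apply Lemma~\ref{lem:loc}. Every such map lies in a fiber.

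The fixed locus over $\infty$ contributes $c/[i](u)$ for some $i\ne0$, where $c\in\Lambda_T$ is the prescribed coefficient of the correlator on $Y$.

A fixed map over $0$ sends the root to $x$. It consists of a core, the largest connected subcurve through the root that maps to $X$, and of legs. The fixed locus is the fiber product over $X$ of the stacks of cores and of legs, divided by the permutations of the legs. As in \cite{GP}, its virtual normal bundle is
\[
N_{X/W}|_x+R\Gamma\bigl(\mathrm{core},N_{X/W}(-x_0)\bigr)+\sum_{\text{legs}}\bigl(N_{\mathcal Z}^{\vir}-f^*N_{X/W}+\sT\otimes\Psi^{-1}\bigr).
\]
So these loci contribute $\eu(N_{X/W}|_x)^{-1}$ times a sum of coefficients of the correlators on $X$, which is zero. Hence $c/[i](u)$ is regular, and $c=0$.
\end{proof}

\subsection{Algebraic insertions}
The legs need not come from an ambient space. The next lemma allows us to replace them by insertions that do, and it is the reason for condition \eqref{star}.

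Call an insertion \emph{algebraic} if its class is a quotient of Euler classes of algebraic bundles. Recall that the Chern--Dold character identifies $\MU(X)\otimes\Q$ with $H^{\mathrm{ev}}(X,\Q)\otimes\MU(\pt)$. We say that $\rho\in\MU(X\times X)$ \emph{fixes algebraic classes} if $\gamma\mapsto\pr_{2*}(\pr_1^*\gamma\cdot\rho)$ is the identity on the rational classes whose character has algebraic components. For an insertion $a=(Z,f,\alpha)$, put
\[
a^\rho=\bigl(Z\times X,\ \pr_2,\ \alpha\cdot(f\times1)^*\rho\bigr).
\]

\begin{lemma}\label{lem:alg}
If $\rho$ fixes algebraic classes and the inputs $a,t$ are algebraic, then $\langle g;a;t\rangle_\beta=\langle g;a^\rho;t^\rho\rangle_\beta$.
\end{lemma}

\begin{proof}
Write $\rho=[\Delta_X]+\theta$. Then $t^\rho$ is equivalent to $t+t^\theta$, and similarly for $a$. It suffices to show that every integral containing a placement of $t^\theta$ or $a^\theta$ is zero. We check this before reduction modulo $\fm^v$, using \eqref{eq:char}.

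Let $K\subset H^*(X,\Q)$ be the orthogonal complement of the algebraic classes. The Todd class of $X$ is algebraic, so the hypothesis says that the character of $\theta$ has its components in $K\otimes H^*(X)$.

Suppose that $(Z,f,\alpha)^\theta$ is placed $m\ge1$ times. The moduli stack then has the form $[M'\times Z^m/\Sigma_m]$. On a component of its inertia stack, $\Z_p^h$ acts on $\{1,\dots,m\}$. Up to a finite covering, the component is a product $M''\times\prod_oZ_o$ over the orbits $o$, where each $Z_o$ is a component of $IZ$. The virtual class is the product class.

The character of $P_m(\theta)$ is a product over the orbits. The factor for $o$ is pulled back from the class on $X\times X$ obtained by restricting $P_{|o|}(\theta)$ to the diagonal and evaluating its character at a transitive action. This operation on $\theta$ is natural. It is also additive, since the proper transfers in \eqref{eq:sum} have zero character at a transitive action. Natural additive operations in rational cohomology are scalars in each degree. So the factor lies in $K\otimes H^*(X)\otimes C_0$.

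The rest of the integrand depends on $Z_o$ only through Chern classes of algebraic bundles on $Z_o$. The integral over $Z_o$ therefore pairs $f^*K$ with algebraic classes, and it vanishes.
\end{proof}

\subsection{The criterion}

\begin{theorem}\label{thm:crit}
Let $X$ be smooth and projective, let $L$ be ample, and let $\rho$ fix algebraic classes. Suppose that, for some height $h$,
\begin{equation}\tag{V}\label{V}
\langle1;a^\rho;t^\rho\rangle_\beta=0
\end{equation}
for all $\beta$, all twists $L^{-b}$, all inputs $t$, and all insertions $a$ that vanish at a general point. Then $p^v$ divides $\langle\pt,\gamma_1,\dots,\gamma_m\rangle^Y_{0,\beta}$ for all $Y$, $\beta$ and $\gamma_i$ as in Theorem~\ref{M2}.
\end{theorem}

\begin{proof}
Take $W$ from Lemma~\ref{lem:W}, with $T$ trivial and no twist. Extend a divisor $D$ on $Y$ to the closure of $D\times(\PP^1\setminus0)$. This gives an equivariant line bundle on $W$ with weight zero along both $X$ and $Y$. So each $\gamma_i$ extends to a product of Euler classes on $W$ that vanishes at every point of $X$. Use $\gamma_1$ as $a$ and the other $\gamma_i$ as the $t_i$.

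These insertions are algebraic, and by \eqref{eq:leg} so are the legs. By Lemma~\ref{lem:alg} and \eqref{V}, Proposition~\ref{prop:spec} applies. The coefficient of $\prod\varepsilon_i$ in the correlator on $Y$ thus lies in $\fm^v$. We may assume that the degrees add up to the virtual dimension. Since $\beta$ is simple, the moduli space has no automorphisms, and this coefficient is the ordinary Gromov--Witten invariant.
\end{proof}

\section{Examples}\label{sec:ex}

We verify \eqref{V} for the varieties (A) and (B) satisfying \eqref{star}, where $p^v$ is any prime power dividing $\delta(X)$. In each case the height is chosen by Lemma~\ref{lem:height}, in terms of the dimension of $\bP$.

\begin{example}[Cyclic covers]\label{ex:cyc}
Here $v=1$, $p\le d$ and $p\nmid r$. The non-invariant cohomology of $X$ is that of nontrivial rank-one local systems on the affine variety $V\setminus\{f=0\}$. By Artin vanishing and duality it lies in degree $n$. Hence $X$ and $V$ have the same numerical curve classes over $\Q$, and by \eqref{star} all algebraic classes on $X$ are pullbacks.

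The class $\omega=\pi_*1\in\MU(V)$ has rank $r$, so it is a unit. Put $\rho=(\pi\times\pi)^*\Delta_{V*}(\omega^{-1})$. It acts by $\gamma\mapsto\pi^*(\omega^{-1}\pi_*\gamma)$, so it fixes algebraic classes. The insertion $(Z,f',\alpha)^\rho$ is equivalent to the pullback of the insertion $(Z,\pi f',\alpha\,\omega^{-1})$ on $V$. The latter vanishes at a general point if the original insertion does.

Embed $V$ in $\bP=\PP^M$ by $L$, and take $\cV=\cO(d)-\cO(e)$, with $\kappa$-weights $r$ and $1$. The class $R_\beta$ has no pole in $\kappa$, because the $ri$-th factor of its numerator is $[r]$ of the $i$-th factor of its denominator. The equivariant map $\sigma\mapsto\sigma^r$ from $H^0(C,\cO(e)(-x_0))$ to $H^0(C,\cO(d)(-x_0))$ vanishes only at zero. By the Thom isomorphism the Euler class of the source divides that of the target, so $\Omega$ has no pole either. Thus $\cV$ is admissible.

Stable maps to $X$ with root over $\pi(x)$ are the zeros of $\sigma^r-f$ in the total space of $H^0(C,L^e)$, over the stack of maps to $V$. The zero locus stays proper when $f$ is scaled to $0$. Its class therefore pushes forward to $\Omega\cdot([r](\kappa)/\kappa)|_{\kappa=0}=r\Omega$. The deck group permutes the $r$ points over $\pi(x)$ and preserves pulled-back inputs. So the correlators in \eqref{V} are $\Omega$-twisted correlators on $V$.

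In degree $k\geq1$ we have $R_\beta(u)|_x=\prod_{ek<i\le dk}[i](u)$. Let $q\le pk\le dk$ be the least power of $p$ exceeding $k$. If $q>ek$, then $q$ lies in the interval $(ek,dk]$. Otherwise this interval has length at least $ek\ge q$ and contains a multiple of $q$. In both cases $\Phi_q$ divides $R_\beta(u)|_x$. Lemma~\ref{lem:height} and Theorem~\ref{thm:van} give \eqref{V}.
\end{example}

\begin{example}[Complete intersections]\label{ex:ci}
Put $j=\lceil n/2\rceil-1\ge1$, $N=n+c$ and $s=N-j-1$. A general complete intersection containing a linear space of dimension at most $n/2$ is smooth. Choose a smooth $X_0\supset\Pi=\PP^j$ with the same multidegree as $X$, and identify the cobordism rings of $X$ and $X_0$ along a path of smooth complete intersections.

\emph{The correspondence.} Let $\xi_i=\eu(\cO(1))^i$ for $i\le n/2$. For $n/2<i\le n$, let $\xi_i$ be the class of a linear subspace of $\Pi$ of dimension $n-i$. By the Lefschetz theorem these classes are part of a basis of the free module $\MU(X)$, and we choose the remaining basis vectors to vanish at a point. Let $\xi_i^\vee$ be the Poincar\'e dual vectors, so that $\xi_0^\vee$ is the class of a point. Rationally, the $\xi_i$ span the classes whose character is a polynomial in the hyperplane class. So by \eqref{star}, $\rho=\sum\xi_i^\vee\otimes\xi_i$ fixes algebraic classes.

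Every insertion $a^\rho$ has the form $(Z\times X,\pr_2,\sum\alpha_i\otimes\xi_i)$, and $\alpha_0=0$ if $a$ vanishes at a general point. Insertions of this form make sense along the whole path. By deformation invariance, we may compute \eqref{V} on $X_0$.

\emph{Passage to a blowup.} Let $X'=\mathrm{Bl}_\Pi X_0$, with exceptional divisor $\Xi$. Projection from $\Pi$ embeds $X'$ in $\bP=\PP^N\times\PP^s$ as the regular zero locus of a section of the globally generated bundle
\[
\cV=\mathcal Q\otimes\cO(1,0)\oplus\bigoplus_i\cO(d_i-1,1),\qquad\mathcal Q=\cO^{s+1}/\cO(0,-1).
\]
The hyperplane classes generate $\MU(\Xi)$, and $\cO(\Xi)=\cO(1,-1)$. Hence every class pushed forward from $\Xi$ is the restriction of a class on $\bP$ that vanishes at points. This applies to the pullbacks of the $\xi_i$ with $i>n/2$.

The variety $W=\mathrm{Bl}_{\Pi\times0}(X_0\times\PP^1)$ is a degeneration of $X_0$ to $X'$, with $N_{X'/W}=\cO(-1,1)$. Our insertions and twist pull back to it, and its legs map to $\Xi$. By the K\"unneth decomposition of the diagonal of $\Xi$, each leg is equivalent to the restriction of an insertion on $\bP$ that vanishes at $x$. By \cite{KKP}, the correlators on $X'$ in Proposition~\ref{prop:spec} are therefore $\Omega$-twisted correlators on $\bP$. It remains to check the hypothesis of Theorem~\ref{thm:van}.

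\emph{The divisibility.} Give $\cV$ the $\kappa$-weight $1$. For $\beta=(k,l)$,
\[
J_\beta(\cV;\sT)=\mathcal Q(1,0)\sum_{i=1}^k\sT^i+\cO(1,-1)\sum_{i=k-l+1}^k\sT^i+\sum_{\nu=1}^c\cO(d_\nu-1,1)\sum_{i=1}^{(d_\nu-1)k+l}\sT^i.
\]
This is a vector bundle, and so is $R\Gamma(C,\cV(-x_0))$. Thus $\cV$ is admissible. If $l>k$, the second sum contains $\sT^0$, and $R_\beta(u)|_x=0$. If $l\le k$, then
\[
R_\beta(u)|_x=\frac{[k]!^{s+1}}{[k-l]!}\prod_i[(d_i-1)k+l]!,\qquad D_\beta=[k]!^{N+1}[l]!^{s+1}.
\]
Let $k\ge1$. The least power of $p$ exceeding $k$ is at most $pk$. So the number of factors $\Phi_q$ with $q>k$ in $R_\beta(u)|_x$ is at least
\[
\sum_i\sum_{q>k}\Bigl\lfloor\frac{(d_i-1)k}q\Bigr\rfloor\ \ge\ \sum_i\sum_{w\ge1}\Bigl\lfloor\frac{d_i-1}{p^w}\Bigr\rfloor=v_p\Bigl(\prod_i(d_i-1)!\Bigr).
\]
Since $D_\beta$ divides $[k]!^{N+s+2}$, Lemma~\ref{lem:height} settles the third case in the definition of $\delta(X)$.

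In the first two cases $p=2$. Write
\[
R_\beta(u)|_x=[k]!^{N+1}G,\qquad G=\frac{\prod_i[(d_i-1)k+l]!}{[k]!^{j+1}[k-l]!},
\]
and let $\nu_q$ be the exponent of $\Phi_q$ in $G$. By Lemma~\ref{lem:height}, it suffices to show that all $\nu_q\ge0$, and that $\sum_{q>l}\nu_q\ge v$ when $l\ge1$. Let $q_l\le2l$ and $q_k\le2k$ be the least powers of $2$ exceeding $l$ and $k$.

For quadrics with $n\le2c-2$, we have $c\ge j+2$ and
\[
\nu_q\ge(c-j-2)\fl{(k+l)/q}+\fl{2l/q}\geq0.
\]
At $q=q_l$ this is at least $c-j-1=c-\lceil n/2\rceil$, as required. For multidegree $(2,\dots,2,3)$ with $n\le2c$, we have $c-1\ge j\ge1$ and
\[
\nu_q\ge\Bigl(\Bigl\lfloor\frac{2k+l}q\Bigr\rfloor-\Bigl\lfloor\frac kq\Bigr\rfloor-\Bigl\lfloor\frac{k-l}q\Bigr\rfloor\Bigr)+\Bigl(\Bigl\lfloor\frac{k+l}q\Bigr\rfloor-\Bigl\lfloor\frac kq\Bigr\rfloor\Bigr).
\]
The first bracket is at least $\fl{2l/q}$, and it is positive at $q_l$ and at $q_k$. If $q_l=q_k$, the second bracket is positive there too. So $\sum_{q>l}\nu_q\ge2$. This proves \eqref{V} in all cases.
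\end{example}

Theorem~\ref{thm:crit}, applied to each prime power dividing $\delta(X)$, now gives the congruence.

\begin{theorem}\label{thm:div}
Let $X$ be as in \textup{(A)} or \textup{(B)} and satisfy \eqref{star}, and let $Y$ be a smooth projective variety birational to $X$. For every simple class $\beta$ and all nonempty products of divisor classes $\gamma_1,\dots,\gamma_m$, $m\ge1$, the integer $\langle\pt,\gamma_1,\dots,\gamma_m\rangle_{0,\beta}^Y$ is divisible by $\delta(X)$.\qed
\end{theorem}

\begin{theorem}\label{thm:conic}
Let $X$ be as in Theorem~\ref{thm:div}. If $X$ is ruled, then $\delta(X)=1$. If $X$ is birational to a conic bundle, then $\delta(X)\le2$. For odd $n\ge3$, the complete intersections of a given multidegree include a smooth one birational to a conic bundle exactly in the cases listed in Theorem~\ref{M1}, and no cyclic cover with $d\ge4$ is birational to a conic bundle.
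\end{theorem}

\begin{proof}
Let $Y\to B$ be a conic bundle with $Y$ smooth and projective, and let $\beta$ be the class of a fiber. The only stable map of class $\beta$ through a general point is the fiber, so $\beta$ is simple and $\langle\pt,-K_Y\rangle_\beta=2$. For $Y=B\times\PP^1$, a section gives the invariant $1$. This proves the first two claims.

For a cyclic cover with $d\ge4$, Bertrand's postulate gives a prime strictly between $d/2$ and $d$. It is odd and does not divide $r$, so $\delta(X)>2$. For complete intersections of odd dimension, $\delta(X)\le2$ holds exactly in the listed cases. We exhibit conic bundles in these cases.

Take a general $X$ containing $\Pi=\PP^j$, with $j\le n/2$. The fibers of the projection from $\Pi$ are complete intersections of multidegree $(d_i-1)$ in $\PP^{j+1}$. For $(2,\dots,2,3)$ and $j=c$, they are conics. For quadrics with $n\ge2c-1$ and $j=c-1$, they are points, so $X$ is rational.

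For quadrics with $n=2c-3$, take $j=c-2$ and use the construction of \cite{Bea}. The span of $\Pi$ and a general point of $X$ lies in exactly one quadric of the linear system. This makes $X$ birational to the variety of pairs consisting of a quadric of the system and a $(c-1)$-plane in it containing $\Pi$. That variety is a quadric bundle over $\PP^{c-1}$ of relative dimension $c-2\ge1$. A linear projection of its generic fiber gives a conic bundle.
\end{proof}

\begin{theorem}\label{thm:fib}
Let $X$ be as in Theorem~\ref{thm:div}, and let $Y\to B$ be a fibration with $Y$ birational to $X$.
\begin{itemize}
\item[(a)] If the general fiber is a rational surface, then $8\nmid\delta(X)$.
\item[(b)] If the generic fiber is a smooth complete intersection in $\PP^N_{\C(B)}$ of multidegree $(d_i')$ with $\sum d_i'<N$, then $\delta(X)$ divides $\prod d_i'!$.
\item[(c)] If the general fiber is uniruled of dimension $m$, then $\delta(X)\le C(m)$ for a constant $C(m)$.
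\end{itemize}
\end{theorem}

\begin{proof}
Any smooth projective model of the generic fiber spreads out to a smooth projective $Y$, to which its line bundles extend. Invariants of $Y$ through a point, in classes contracted over $B$, are sums of invariants of a general fiber.

(a) By the minimal model program for surfaces over $\C(B)$, and by Theorem~\ref{thm:conic}, we may assume that the fibers are del Pezzo surfaces. For $\PP^2$, the lines give $\langle\pt,K^2\rangle=9$. Otherwise, the least anticanonical degree of a rational curve through a general point is $2$. In degrees $1,\dots,8$ the number of these curves is
\[
5130,\quad138,\quad27,\quad10,\quad5,\quad3,\quad2,\quad1\text{ or }2.
\]
In degree at least $3$ these are the numbers of conic pencils. In degree $2$ there are $126$ pencils, and $-K$ contributes $12$. In degree $1$ there are $2160$ pencils, $240$ classes contributing $12$ each, and $-2K$ contributes $90$ \cite{GoP}. The sum of the invariants $\langle\pt,-K\rangle_\beta$ is twice the number in the list, and it is never divisible by $8$.

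(b) Put $i=N-\sum d_\nu'\ge1$. The lines through a general point of the fiber sweep out a cone of dimension $i$ and degree $\prod d_\nu'!$. So the invariants $\langle\pt,H^i\rangle_\beta$ of the classes of lines add up to $\prod d_\nu'!$.

(c) By \cite{BCHM} we may replace the fibration by a Mori fiber space, whose generic fiber is a terminal Fano variety of dimension between $1$ and $m$. These varieties are bounded \cite{Bir}, so the generic fiber gives a point of a fixed Hilbert scheme of finite type. Stratify this scheme so that the universal family has a simultaneous projective resolution over each stratum. We obtain a model $Y$ with a line bundle $A$, very ample on the general fiber, such that the polarized fiber belongs to one of finitely many smooth families.

Let $k$ be the least $A$-degree of a rational curve through a very general point of the fiber. The curves of degree $k$ through this point are free, and their classes are simple. They form a smooth projective scheme, on which the condition of meeting $A^2$ is an ample divisor. So each class that occurs has a positive invariant $\langle\pt,A,A^2,\dots,A^2\rangle_\beta$. The sum of these invariants is a positive multiple of $\delta(X)$. It is a deformation invariant of the polarized fiber, so it takes finitely many values.
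\end{proof}

Parts (a) and (b) are sharp for hypersurfaces. A smooth quartic of dimension $n\ge5$ containing a plane is birational to a fibration in cubic surfaces. For $n\ge2d-1$, a smooth hypersurface of degree $d$ containing a $\PP^{d-1}$ is birational to a fibration in hypersurfaces of degree $d-1$ in $\PP^d$. The second example also shows that the modulus $(d-1)!$ in Theorem~\ref{thm:div} cannot be increased.

\appendix

\section{The boundary formula}\label{app}

We prove Proposition~\ref{prop:tails}. Throughout, $\kappa$ is inverted: classes lie in the inverse limit of $\MU(-)((\kappa))$ over finite subcomplexes. By admissibility, both sides of the proposition are power series in $\kappa$, so we may set $\kappa=0$ at the end.

Let $\iota\colon D\to M$ be the normalization of a normal crossing divisor in a smooth quotient stack, with normal bundle $N$. Let $\iota^{[s]}\colon D^{[s]}\to M$ be the stack of points with $s$ distinct unordered branches.

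\begin{lemma}\label{lem:nc}
Let $\mathbb F$ be a virtual bundle on $D$ with $\kappa$-weights prime to $p$. Suppose that $N$ and $\mathbb F$ are pulled back from a space $B=B'\times B\C^\times$, where $N$ has weight one for the last factor. Suppose also that $\eu(\mathbb F\otimes(1-N^{-1}))=1+\gamma\,\eu(N)$ on $B$. Then
\[
\eu(\iota_!\mathbb F)=\sum_{s\ge0}\iota^{[s]}_*P_s(\gamma).
\]
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the space of finite configurations in $\mathbb R^\infty$ labelled by the Thom space of $N\to B$. It classifies immersions whose normal bundle is pulled back from $B$. The class $\iota_!\mathbb F$ in topological $K$-theory is pulled back from $\mathcal C$. So are the classes $\iota^{[s]}_*c_s$, for $c_s$ a class on $B_s=(B^s)_{h\Sigma_s}$, because the multiple point immersions represent the James--Hopf maps \cite{KS}. It suffices to prove the identity on $\mathcal C$.

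By the stable splitting of $\mathcal C$ \cite{Sna}, the difference of the two sides has the form $\sum_s\iota_*^{[s]}c_s$. If $c_s$ is the first nonzero term, the difference restricts to $c_s\,P_s(\eu(N))$ on the subspace $B_s\subset\mathcal C$ of $s$ points labelled in the zero section. This restriction is nonzero. Indeed, after pullback by the diagonal action $B\C^\times\times B_s\to B_s$, the class $P_s(\eu(N))$ becomes, over each finite subcomplex of $B_s$, the $s$-th power of the new parameter plus a nilpotent class. Such a class is not a zero divisor.

On the other hand, the left side restricts on $B_s$ to $P_s(1+\gamma\,\eu(N))$. The right side restricts to the sum of the transfers of $P_i(\gamma\,\eu(N))\times1$. These agree by \eqref{eq:sum}. So every $c_s$ is zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tails}]
Let $M$ be the quotient of $\overline{\mathcal M}_{0,1+m}(\bP,\beta)$ by $\Sigma_m$, and let $D$ be the stack of maps with one chosen tail. On $D$, let $\beta'$ be the class of the tail, $\Psi'$ its cotangent line at the node, and $\sT$ the tangent line of the other branch. Then $N=\sT\otimes\Psi'^{-1}$. We first show that, in $K$-theory,
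\begin{equation}\label{eq:K}
J_\beta(\cV;\Psi)-R\Gamma(C,\cV(-x_0))=\iota_!\mathbb F,\qquad
\mathbb F=\frac{J_{\beta'}(\cV;\sT)-J_{\beta'}(\cV;\Psi')}{1-N^{-1}},
\end{equation}
where the quotient is taken as a Laurent polynomial in $\sT$ and $\Psi'$.

By additivity, take $\cV=\cG$ to be a line bundle. Define the weight of a tail as its total degree plus its number of markings. By stability, a proper subtail has smaller weight. So the tails of a given weight sweep out disjoint smooth divisors $\cT$ in the universal curve. In order of increasing weight, twist $\cG$ by $k\cT$, where $k$ is the degree of $\cG$ on the tail. The final bundle has all its degree on the component of the root. It is therefore a multiple of $x_0$, up to a bundle from $M$, and the cohomology of its twist by $-x_0$ has class $J_\beta(\cG;\Psi)$.

Consider one step, with $k\ge0$. It adds the restrictions to $\cT$ of the twists by $i\cT$, for $1\le i\le k$. Such a restriction has degree $k-i$ on the root component of the tail and degree zero on its other components. Its fiber at the node is $\cG\otimes\sT^i$. The step thus contributes
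\[
\cG\otimes\sum_{i=1}^k\sT^i\,\frac{\Psi'^{\,k-i+1}-1}{\Psi'-1}=\frac{J_{\beta'}(\cG;\sT)-J_{\beta'}(\cG;\Psi')}{1-N^{-1}}.
\]
For $k<0$ the same formula holds, with $\sum_{i=1}^k$ read as $-\sum_{i=k+1}^0$. This proves \eqref{eq:K}.

Now apply Lemma~\ref{lem:nc}. Take for $B$ the disjoint union over $\beta'$ of copies of $\bP\times B\C^\times\times B\C^\times$, recording the image of the node, $\Psi'$ and $\sT$. Take $\gamma=\mu_{\beta'}(\tau,\psi')/R_{\beta'}(\psi')$. We obtain
\begin{equation}\label{eq:allnodes}
R_\beta(\psi)=\Omega\sum_s\iota^{[s]}_*P_s(\gamma),
\end{equation}
a sum over all sets of nodes. Group these sets according to their members closest to the root, which cut off disjoint tails. On the corresponding stratum, $\Omega$ is the product of $\Omega_{\mathrm{core}}$ and the classes $\Omega$ of the tails. By \eqref{eq:sum}, and by the compatibility of power operations with Gysin maps and iteration, the sums over the sets of nodes inside the tails can be taken inside $P_s$. By \eqref{eq:allnodes} for the tails, each tail then carries the class $\gamma\,R_{\beta'}(\psi')=\mu_{\beta'}$. This is the formula of the proposition.
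\end{proof}

\end{document}
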